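# A model with exactly one Suslin line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is consistent with ZFC that there is exactly one Suslin line up to order isomorphism, and that any two normal Suslin trees are isomorphic on a club. In this model there is a Suslin tree, but no product of two Suslin trees is Suslin. In particular, the existence of a Suslin tree does not imply the existence of a free one. No large cardinals are used.

## 1. Introduction

A *Suslin line* is a dense, Dedekind complete, ccc linear order without endpoints in which no nonempty open interval is separable. These normalizations are needed for uniqueness to make sense. A normal Suslin tree is *$n$-free* if the product of the cones at any $n$ distinct nodes of one level is Suslin. It is *free* if it is $n$-free for every $n$. Jensen constructed a free tree from $\diamondsuit$ [DJ].

If Suslin's hypothesis fails, how varied must the counterexamples be? We answer two forms of this question.

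1. If there is a Suslin line, must there be two non-isomorphic ones?
2. If there is a Suslin tree, must there be a free one?

As far as I know, the second question goes back to Shelah and Zapletal [SZ]. The strongest earlier results I know are the following.

- Abraham and Shelah [AS, §4] built a model with a Suslin tree in which every Aronszajn tree is special or contains a Suslin tree.
- Krueger [K, Theorem 4.1] built a model with a Suslin tree in which any two normal Aronszajn trees *without Suslin subtrees* are club isomorphic. He also showed that one given free tree can be made $n$-free but not $(n+1)$-free [K, Theorem 4.3].
- Scharfenberger-Fabian [SF1] used $\diamondsuit^+$ to construct a Suslin algebra whose maximal chains are all isomorphic. This gives uniqueness among the lines arising from that algebra, but other Suslin lines exist under $\diamondsuit^+$.
- If there is a strongly homogeneous Suslin tree, then there is a free one; see Larson [L] and [SF2, Theorem 2.4].

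**Theorem.** *Assume GCH and let $S$ be a free Suslin tree. There is a proper, $\aleph_2$-cc forcing extension in which $S$ is Suslin and the following hold.*

1. *Any two normal Suslin trees are isomorphic on a club. The isomorphism can be chosen to preserve any given lexicographic orderings.*
2. *There is exactly one Suslin line up to order isomorphism.*
3. *No product of two Suslin trees is Suslin. In particular, there is no $2$-free Suslin tree.*

The hypotheses hold in $L$, so both questions have negative answers. In the extension the Suslin line is isomorphic to its reverse and to each of its open intervals, so there is no rigid Suslin line. There is also exactly one Suslin algebra of density $\aleph_1$, since these algebras are the completions of Suslin trees.

**Method.** The starting point is the approach of Mildenberger and Shelah [MS]. They preserve a Suslin tree by keeping its nodes of height $M\cap\omega_1$ generic over a countable model $M$. They treat these nodes like Cohen reals over transitive models that need not be elementary, and they carry the genericity of a prescribed set of nodes through countable support limits.

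We apply this idea to tuples of nodes. A new isomorphism makes some nodes computable from others, so the set of generic tuples must shrink. We therefore maintain a partition of the level into mutually generic classes. An isomorphism is allowed to link classes only along a forest, and a dense supply of unlinked classes is reserved for each later step.

Our isomorphism forcing adds side conditions to the finite-condition forcing of [AS, §5], combined with Baumgartner's method of adding a club by finite conditions. The forest requirement is related to the notion of separation that Krueger and Stejskalová [KS] use to add automorphisms to a free tree.

## 2. Preliminaries

Stronger forcing conditions are smaller, except that trees grow upwards.

A *tree* means a rooted tree $T\subseteq H(\omega_1)$ of height $\omega_1$ with countable levels $T_\alpha$ such that:

- every node has extensions at all higher levels;
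- nodes of limit height are determined by their predecessors.

Up to isomorphism this includes all normal $\omega_1$-trees. A *subtree* is a downward closed subset that is again a tree. The *cone* $T^t$ is the subtree of nodes comparable with $t$. We write $T_1\otimes\dots\otimes T_k$ for the levelwise product and $S^n$ for the levelwise power.

In a Suslin tree every dense open set contains a whole level. Consequently:

**(F1)** Every uncountable downward closed subset of a Suslin tree contains a cone.

An *ordered tree* has a linear order $\prec$ on each level, such that $s\prec t$ implies $s'\prec t'$ whenever $s'\ge s$ and $t'\ge t$ have equal height. Every tree can be ordered lexicographically in this way.

A *morphism* $\pi:T\to U$ is a map $T{\restriction}C\to U{\restriction}C$, for some club $C\subseteq\omega_1$, that preserves height and the tree order. It need not respect $\prec$. It is *onto* if its range is $U{\restriction}C$. The next lemma is due to Lindström; see [K, Proposition 3.1].

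**Lemma 1.** *Let $T$ be Suslin and let $t\in T$ force that $\dot b$ is a cofinal branch of a tree $U$. Then there is a morphism $\pi:T^t\to U$ such that $s\Vdash\pi(s)\in\dot b$ for all $s\in\operatorname{dom}\pi$.*

*Proof.* For each $\beta$ there is $g(\beta)<\omega_1$ such that all nodes of $T^t$ of height $g(\beta)$ decide $\dot b$ at level $\beta$. Let $\alpha>\operatorname{ht}(t)$ be a limit ordinal closed under $g$. Each node of height $\alpha$ decides $\dot b$ below $\alpha$, and hence at level $\alpha$. These decisions define $\pi$. ∎

Throughout, $M$ is a countable elementary submodel of a sufficiently large $H(\theta)$, $\delta=M\cap\omega_1$, and $\bar M$ is the transitive collapse of $M$. If $X\in M$ and $X\subseteq H(\omega_1)$, the collapse sends $X$ to $X\cap M$. In particular, it sends a tree $T\in M$ to $T{\restriction}\delta$.

When discussing genericity, we identify a node of height $\delta$ with its branch of predecessors. We use the product lemma and three standard facts.

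**(F2)** A tree $T\in M$ has no uncountable antichain if and only if every node of $T_\delta$ is generic over $\bar M$.

Indeed, a maximal antichain $A\in M$ is countable exactly when every node of $T_\delta$ extends a member of $A\cap M$. Compare [MS, Lemma 1.15].

**(F3)** If a branch $b$ is generic over $N$, and every node of $b$ has an extension in a set $W\in N$, then $b$ meets $W$.

**(F4)** If $x,z$ are mutually generic over $\bar M$, and $u\in\bar M[x]$ is generic over $\bar M$, then $u$ is generic over $\bar M[z]$.

For (F4), note that $z$ is generic over $\bar M[u]\subseteq\bar M[x]$.

## 3. Good models

Fix the tree $S$ of the theorem and an ordering of it. The next three sections will be applied in forcing extensions, so we do not assume there that $S$ is still free.

A *family* is a set $\mathcal T$ of subtrees of finite powers of $S$ that contains $S$ and is closed under taking cones. Let $S,\mathcal T\in M$, and let $T\in\mathcal T\cap M$ be a subtree of $S^n$. A *point of $T$* is a tuple $x\in(S_\delta)^n$ such that $x{\restriction}\beta\in T$ for all $\beta<\delta$. Every member of $T_\delta$ is a point, but a point need not belong to $T$. A point is always considered together with its tree.

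**Definition.** $M$ is *good for $\mathcal T$* if $S_\delta$ has a partition into *classes* such that:

- **(G1)** The entries of each point lie in one class, called the class of the point.
- **(G2)** Every finite subset of a class is contained in the set of entries of some point.
- **(G3)** If $x_1,\dots,x_k$ are points of $T_1,\dots,T_k$ in distinct classes, then $(x_1,\dots,x_k)$ is generic over $\bar M$ for $T_1\otimes\dots\otimes T_k$.

The partition is unique: two nodes lie in the same class exactly when they are entries of a common point.

If some $M$ is good for $\mathcal T$, then every member of $\mathcal T$ is Suslin. Indeed, (F2) and elementarity exclude uncountable antichains. Since $S$ splits, it has no cofinal branch, and so neither does any subtree of $S^n$.

Call $Y\subseteq S_\delta$ *separated* if its members lie in distinct classes. Call it *dense* if every node of $S{\restriction}\delta$ has infinitely many extensions in $Y$.

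**Lemma 2.** *If $S$ is free and $\mathcal T_0$ is the family of its cones, then every $M\ni S$ is good for $\mathcal T_0$, with singleton classes.*

*Proof.* Finitely many distinct nodes of $S_\delta$ have distinct predecessors at some level below $\delta$. Apply (F2) to the product of the corresponding cones. ∎

Let $\operatorname{Sp}(U)$ be the poset of finite partial functions $U\to\omega$ that are injective on chains. It specializes $U$, and it is ccc if $U$ has no cofinal branch [BMR]. The next lemma is a variant of [K, Theorem 3.4].

**Lemma 3.** *Let $M$ be good for $\mathcal T$ and let $U\in M$ be a tree. Suppose every finite product of members of $\mathcal T$ forces that $U$ has no cofinal branch. Then $\operatorname{Sp}(U)$ is ccc and forces that $M[G]$ is good for $\mathcal T$, with the same classes.*

*Proof.* The tree $U$ has no cofinal branch, so $P=\operatorname{Sp}(U)$ is ccc. Only (G3) needs checking. Let $x=(x_1,\dots,x_k)$ and $Q=T_1\otimes\dots\otimes T_k$ be as in (G3).

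The forcing $Q$ preserves $\omega_1$, since making the height of $U$ countable would give $U$ a cofinal branch. Hence $Q$ adds no $\omega$-sequences of ground model sets: the generic branch decides all terms of such a sequence below some countable level.

The poset $P$ is unchanged and ccc in the $Q$-extension, so $Q$ adds no maximal antichains of $P$. By elementarity, every maximal antichain of $P\cap M$ in $\bar M[x]$ lies in $\bar M$. Thus $G\cap M$ is generic over $\bar M[x]$. By the product lemma, $x$ is generic over $\bar M[G\cap M]$, which is the collapse of $M[G]$. ∎

## 4. The isomorphism forcing

Assume CH and fix a bijection $e:\omega_1\to H(\omega_1)$. Assume that $S$ is Suslin, and let $U$ be an ordered Suslin tree.

A countable limit ordinal $\alpha>0$ is *suitable* if the following holds in both trees. Whenever $s<x$ and $\operatorname{ht}(x)=\alpha$, there are $t_-,t_+>s$ of height below $\alpha$ such that
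$$t_-\prec x{\restriction}\operatorname{ht}(t_-),\qquad x{\restriction}\operatorname{ht}(t_+)\prec t_+ .$$

If $M$ contains both ordered trees, then $\delta$ is suitable. Suppose, for example, that $t_-$ does not exist. Then $s$ has a leftmost extension at every higher level below $\delta$. By elementarity it has one at every higher level, and these extensions generate a cofinal branch. This is impossible. In particular, the suitable ordinals are unbounded in $\omega_1$, and hence also in $\delta$.

A *rule at $\alpha$* is a set $\Gamma\subseteq S_\alpha\times U_\alpha$ such that:

- for all $x\in S_\alpha$ and $t\in U{\restriction}\alpha$, there is $u>t$ with $(x,u)\in\Gamma$;
- for all $u\in U_\alpha$ and $s\in S{\restriction}\alpha$, there is $x>s$ with $(x,u)\in\Gamma$.

One example is the *full rule* $S_\alpha\times U_\alpha$.

**Definition.** A condition in $P=P(U)$ is a tuple $p=(a_p,A_p,\langle\Gamma^p_\alpha:\alpha\in a_p\rangle,f_p)$ such that:

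1. $a_p$ is a finite set of suitable ordinals, and $A_p$ is a finite set of intervals $(\beta,\gamma]\subseteq\omega_1$ disjoint from $a_p$.
2. $\Gamma^p_\alpha$ is a rule at $\alpha$, and $\Gamma^p_\alpha\in e[\alpha']$ whenever $\alpha<\alpha'$ belong to $a_p$.
3. $f_p$ is a finite subset of $\bigcup_{\alpha\in a_p}\Gamma^p_\alpha$. Its part $f_p^\alpha$ at each level $\alpha$ is a strictly $\prec$-increasing partial function.
4. If $(x,u)\in f_p^\alpha$ and $\beta\in a_p\cap\alpha$, then $(x{\restriction}\beta,u{\restriction}\beta)\in f_p$.

A stronger condition enlarges $a_p$, $A_p$ and $f_p$, and keeps the rules already assigned.

Given $p$, every sufficiently large suitable ordinal can be added as a new top level, with any rule. If $p,P,e$ and the ordered trees belong to $M$, then $\delta$ can be added in this way, because $M\cap H(\omega_1)=e[\delta]$.

**Lemma 4.**

*(a) Let $\alpha\in a_p$. Any node of $S_\alpha$ can be added to $\operatorname{dom}f_p$, and any node of $U_\alpha$ to $\operatorname{ran}f_p$, by enlarging only $f_p$.*

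*(b) If $G$ is generic, then $C=\bigcup_{p\in G}a_p$ is closed and unbounded in $\omega_1^V$, and $f=\bigcup_{p\in G}f_p$ is an isomorphism of ordered trees $S{\restriction}C\to U{\restriction}C$.*

*(c) If $b$ is $S$-generic over $V[G]$, then the branch generated by $f[b]$ is $U$-generic over $V[b]$.*

*Proof.* (a) By symmetry, consider $x\in S_\alpha\setminus\operatorname{dom}f_p$. By induction, assume that its predecessor $x^-$ at the previous level of $a_p$ already has an image $u^-$. If there is no previous level, let $x^-,u^-$ be the roots.

If no member of $\operatorname{dom}f_p^\alpha$ extends $x^-$, add any $(x,u)\in\Gamma_\alpha^p$ with $u>u^-$.

Otherwise, $x$ has an immediate $\prec$-neighbour $x'$ in $\operatorname{dom}f_p^\alpha$ that extends $x^-$. Say $x'\prec x$, and put $u'=f_p(x')$. Choose $s$ with $u^-\le s<u'$ such that $u'$ is the only member of $\operatorname{ran}f_p^\alpha$ above $s$. By suitability, choose $t_+>s$ of height below $\alpha$ and to the right of $u'$. Add a pair $(x,u)\in\Gamma^p_\alpha$ with $u>t_+$. Then $u$ is the right neighbour of $u'$ in the enlarged range, so the function is still increasing.

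(b) Unboundedness is clear. If $\gamma\notin a_p$ is a limit ordinal, we can add an interval $(\beta,\gamma]$ to $A_p$. So $C$ is closed. The rest follows from (a).

(c) By the product lemma, $G$ is generic over $V[b]$. Let $D\in V[b]$ be dense in $U$, and let $p\in P$. We may assume that $a_p\neq\emptyset$ and that the node of $b$ at level $\max a_p$ has an image $t$. Choose $t'\ge t$ in $D$. Add a sufficiently high level with the full rule, and map the node of $b$ at that level to an extension of $t'$. The conclusion follows by density. ∎

From now on, $M$ contains $P$, $e$ and the ordered trees.

Let $c$ be a finite set of pairs in $S\otimes U$ of one height, greater than all members of $a_p$. Define $p+c$ by adding to $f_p$ all pairs $(x{\restriction}\alpha,u{\restriction}\alpha)$ with $(x,u)\in c$ and $\alpha\in a_p$. The result need not be a condition. For a finite increasing partial function $c\subseteq S_\delta\times U_\delta$, put
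$$P_c=\{p\in P\cap M: p+c\in P\}.$$
If a generic extension $N$ of $\bar M$ contains the branches occurring in $c$, we write $c\in N$. In that case $P_c\in N$.

**Lemma 5.** *Suppose $\delta\in a_r$, and put $d=f_r^\delta$. The part $r{\restriction}\delta$ of $r$ below $\delta$ belongs to $P_d$. Every $p\le r{\restriction}\delta$ in $P_d$ is compatible with $r$.*

*Proof.* Each interval in $A_r$ lies entirely below or entirely above $\delta$, and the rules of $r$ below $\delta$ lie in $e[\delta]\subseteq M$. Thus $r{\restriction}\delta\in M$. It already contains the restrictions of $d$.

For the second assertion, take the coordinatewise union of $p+d$ and $r$. Clauses 1 and 3 are immediate. Clause 2 holds because the rules of $p$ lie in $e[\delta]$. Clause 4 holds because every pair of $f_r$ above level $\delta$ restricts to a pair in $d$. ∎

The next lemma shows that requiring one more pair is harmless if one of its two nodes is generic over everything else.

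**Lemma 6.** *Let $c'=c\cup\{(x,u)\}\subseteq S_\delta\times U_\delta$ be a finite increasing partial function. Let $N$ be a generic extension of $\bar M$ with $c\in N$. Suppose that one of $x,u$ belongs to $N$ and the other is generic over $N$. If $D\in N$ is dense open in $P_c$, then $D\cap P_{c'}$ is dense open in $P_{c'}$.*

*Proof.* By symmetry, assume $x\in N$. Openness is clear, since $P_{c'}\subseteq P_c$. Fix $p\in P_{c'}$. In $N$ define
$$W=\{t\in U{\restriction}\delta:\ \exists p'\in D\ [\,p'\le p\text{ and }(x{\restriction}\max a_{p'},\,t)\in f_{p'}\,]\}.$$

We show that each $s<u$ has an extension in $W$. Take a suitable $\alpha<\delta$ above $\operatorname{ht}(s)$, large enough to be added to $p$ and to distinguish the finitely many nodes in $c'$. Add the level $\alpha$ to $p$ with the full rule, and then add all restrictions of $c'$. This gives $p_1\le p$ in $P_c$ with $f_{p_1}(x{\restriction}\alpha)=u{\restriction}\alpha$.

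Choose $p_2\le p_1$ in $D$. By Lemma 4(a), extend $p_2+c$ to a condition $p_3$ with the same levels whose domain contains $x{\restriction}\max a_{p_3}$. Since $p_3+c=p_3$, we have $p_3\in P_c$, and hence $p_3\in D$. The image of $x{\restriction}\max a_{p_3}$ belongs to $W$ and extends $s$.

By (F3), some $t<u$ belongs to $W$. A witness $p'$ contains the restrictions of $(x,u)$ at all its levels. Hence $p'+c'=p'+c$, and so $p'\in D\cap P_{c'}$. ∎

## 5. The isomorphism forcing preserves goodness

The generic isomorphism $f$ merges classes. To retain (G2), we enlarge the family by fibre products along $f$.

A *diagram* $\Delta$ over $\mathcal T$ consists of the following ground model data:

- a finite nonempty directed graph on a set $I\subseteq\omega$ that is connected and acyclic when directions are ignored;
- a tree $T_i\in\mathcal T$ for each $i\in I$;
- for each arrow $\varepsilon:i\to j$, a coordinate projection $\sigma_\varepsilon:T_i\to S$ and a morphism $\tau_\varepsilon:T_j\to U$.

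We require *nondegeneracy*. If distinct arrows $\varepsilon,\varepsilon'$ have the same source, then $\sigma_\varepsilon(t)\ne\sigma_{\varepsilon'}(t)$ for all $t$ of sufficiently large height. If they have the same target, then $\tau_\varepsilon(t)\ne\tau_{\varepsilon'}(t)$ for all $t$ of sufficiently large height in their common domain.

In $V[G]$, a *solution* of $\Delta$ is a node $(t_i)_{i\in I}\in\bigotimes_{i\in I}T_i$ such that
$$f(\sigma_\varepsilon(t_i))=\tau_\varepsilon(t_j)\qquad\text{for every arrow }\varepsilon:i\to j,\tag{1}$$
with both sides defined. Let $R_\Delta$ be the set of nodes that lie below uncountably many solutions. If it is nonempty, it is a subtree of a power of $S$. On a club of levels, all its nodes are solutions.

Let $\mathcal T^+$ be the set of all nonempty $R_\Delta$. One-vertex diagrams show that $\mathcal T\subseteq\mathcal T^+$. Replacing the $T_i$ by cones shows that $\mathcal T^+$ is closed under cones. So $\mathcal T^+$ is a family.

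**Proposition 7.** *Suppose there is a morphism from a member of $\mathcal T$ onto $U$. Let $M$ be good for $\mathcal T$, and let $Y\subseteq S_\delta$ be dense and separated. Then every $p\in P\cap M$ has an $(M,P)$-generic extension forcing that:*

1. *$M[G]$ is good for $\mathcal T^+$;*
2. *distinct old classes that are disjoint from $Y$ lie in distinct new classes.*

*Proof.* Choose $T^*\in\mathcal T$ and an onto morphism $\pi:T^*\to U$, both in $M$.

**Step 1: classes of nodes of $U$.** Each $u\in U_\delta$ equals $\pi(z)$ for some $z\in T^*_\delta$, and then $u\in\bar M[z]$. All points $z$ with $u\in\bar M[z]$ lie in the same class. Otherwise, (F2), (G3) and (F4) would make $u$ generic over a model containing $u$. Write $[u]$ for this class, and $[x]$ for the class of $x\in S_\delta$.

We claim that for each $t\in U{\restriction}\delta$ there are infinitely many $y\in Y$ such that $[y]=[u]$ for some $u\in U_\delta$ above $t$.

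Choose $t'\in T^*\cap M$ with $\pi(t')\ge t$. By (F1), the first-coordinate projection of $(T^*)^{t'}$ contains a cone $S^s$, with $s\in M$. Every $y\in Y$ above $s$ is the first entry of some $z\in T^*_\delta$ above $t'$. Then $u=\pi(z)$ is as required.

**Step 2: the rule at $\delta$.** Regard each pair $(x,u)\in S_\delta\times U_\delta$ as an edge from $[x]$ to $[u]$ in a multigraph whose vertices are the classes. Paths and components ignore directions. A *forest* has no loops, parallel edges or cycles.

We construct a rule $\Gamma$ at $\delta$ in $\omega$ steps. Each requirement in the definition of a rule specifies a node of height $\delta$ and asks for a partner in a given cone of the other tree. Meet it with a partner whose class meets $Y$, differs from the class of the given node, and is not incident with any earlier edge. This is possible by Step 1 and the assumptions on $Y$.

Each step attaches a previously isolated class that meets $Y$. Consequently $\Gamma$ is a forest, and each of its components contains at most one class disjoint from $Y$.

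Let $q$ be $p$ with the level $\delta$ and the rule $\Gamma$ added. Fix a generic $G\ni q$, and let $\Phi$ be the part of $f$ at level $\delta$. Then $\Phi\subseteq\Gamma$, so $\Phi$ is a forest.

**Step 3: genericity over points.**

*Claim A. Let $x_1,\dots,x_k$, where $k\ge0$, be points in distinct classes $K_1,\dots,K_k$, and put $N=\bar M[x_1,\dots,x_k]$. Let $c\subseteq\Phi$ be finite, with $c\in N$. Suppose no path in $\Phi\setminus c$ joins two distinct $K_i$. Then $G$ meets every dense open $D\subseteq P_c$ that belongs to $N$.*

The objects $N,D,c,K_i$ all belong to $V$. Take $r_0\le q$ in $G$ that contains $c$ and forces the hypothesis about paths. Work in $V$. It suffices to show that every $r\le r_0$ is compatible with a member of $D$. Put $d=f_r^\delta$. By Lemma 5, it suffices to show that $D\cap P_d$ is dense in $P_d$.

Each component of the finite forest $d\setminus c$ contains at most one $K_i$. Root the component at that class if there is one, and arbitrarily otherwise. List the edges as $g_1,\dots,g_m$, proceeding outwards from the roots. Let $L_j$ be the endpoint of $g_j$ farther from the root. Then $L_j$ is not one of the $K_i$ and is not incident with $g_1,\dots,g_{j-1}$. Put $c_j=c\cup\{g_1,\dots,g_j\}$.

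Consider the finitely many classes $L$ that are among the $K_i$ or are incident with $d\setminus c$. By (G2), choose for each such $L$ a point $z_L$ of class $L$ such that $\bar M[z_L]$ contains:

- all nodes of class $L$ occurring in $d\setminus c$;
- the point $x_i$, if $L=K_i$.

Let $N_j=\bar M[\langle z_L:L\ne L_j\rangle]$. This model includes $N$. It contains $c_{j-1}$ and the node of $g_j$ nearer the root. The other node of $g_j$ lies in $\bar M[z_{L_j}]$, so it is generic over $N_j$ by (F2), (G3) and (F4).

Apply Lemma 6 successively to $N_j$ and $D\cap P_{c_{j-1}}\in N_j$. It shows that $D\cap P_{c_j}$ is dense open in $P_{c_j}$ for every $j\le m$. Since $c_m=d$, Claim A follows.

The case $k=0$, $c=\emptyset$ shows that $q$ is $(M,P)$-generic. Thus $M[G]\cap\omega_1=\delta$, and each member of $\mathcal T^+\cap M[G]$ has the form $R_\Delta$ with $\Delta\in M$.

Define a *new class* to be the union of the old classes in one component of $\Phi$. Conclusion 2 follows from Step 2. It remains to verify (G1)–(G3).

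**Step 4: the new points, and (G1).** If $x$ is a point of $T$ and $\tau:T\to U$ is a morphism in $M$, write $\tau(x)$ for the branch of $U{\restriction}\delta$ generated by the nodes $\tau(x{\restriction}\beta)$.

*Claim B. Let $\Delta\in M$ be a diagram. A tuple $x=(x_i)_{i\in I}$ is a point of $R_\Delta$ if and only if each $x_i$ is a point of $T_i$ and*
$$f(\sigma_\varepsilon(x_i))=\tau_\varepsilon(x_j)\qquad\text{for every arrow }\varepsilon:i\to j.\tag{2}$$
*In that case the $x_i$ lie in distinct old classes, and the edges $(\sigma_\varepsilon(x_i),f(\sigma_\varepsilon(x_i)))$ form a connected subgraph of $\Phi$ on these classes.*

If $x$ is a point of $R_\Delta$, its restrictions satisfy (1) at cofinally many levels below $\delta$. This gives (2). Conversely, (2) implies that each $x{\restriction}\beta$ lies below solutions of heights cofinal in $\delta$. By elementarity of $M[G]$, it lies below uncountably many solutions.

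Now assume (2). For $\varepsilon:i\to j$, the node $f(\sigma_\varepsilon(x_i))$ belongs to $\bar M[x_j]$. So the corresponding edge of $\Phi$ goes from the class of $x_i$ to the class of $x_j$. This defines a graph homomorphism from $\Delta$ to $\Phi$.

Distinct arrows sharing a vertex give distinct edges. If they share a source or a target, this follows from nondegeneracy, whose height bound can be taken in $M$. If one enters the vertex and the other leaves it, it follows because $\Phi$ has no loops. Therefore paths in $\Delta$ map to walks without backtracking. A nontrivial such walk in a forest is never closed, so the homomorphism is injective. This proves Claim B and (G1).

**Step 5: (G2).** Let $X$ be a nonempty finite subset of a new class. Take a finite connected subgraph $\Phi_0$ of $\Phi$ whose vertices $K_i$, $i\in I$, cover $X$.

By the old (G2), choose a point $x_i$ of some $T_i\in\mathcal T\cap M$, of class $K_i$, such that:

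- its entries include $X\cap K_i$ and all $S$-nodes of class $K_i$ occurring in $\Phi_0$;
- $\bar M[x_i]$ contains all $U$-nodes of class $K_i$ occurring in $\Phi_0$.

Let $\varepsilon=(y,u)$ be an edge of $\Phi_0$ from $K_i$ to $K_j$. Choose a coordinate projection $\sigma_\varepsilon$ with $\sigma_\varepsilon(x_i)=y$. Apply Lemma 1 in $M$ to a name for $u$. This gives a morphism $\tau_\varepsilon\in M$, defined on a cone of $T_j$ along $x_j$, with $\tau_\varepsilon(x_j)=u$.

Distinct edges of $\Phi$ have distinct $S$-nodes and distinct $U$-nodes. So if we replace each $T_i$ by its cone at $x_i{\restriction}\beta$, for a sufficiently large $\beta<\delta$, we obtain a nondegenerate diagram $\Delta\in M$. By Claim B, $(x_i)_{i\in I}$ is a point of $R_\Delta$. Its entries include $X$.

**Step 6: (G3).** Take points of $R_{\Delta_1},\dots,R_{\Delta_l}$ in distinct new classes, where each $\Delta_n\in M$. Let $I$ be the disjoint union of the vertex sets, and write the concatenation of the points as $x=(x_i)_{i\in I}$. Put
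$$T=\bigotimes_{i\in I}T_i,\qquad R=R_{\Delta_1}\otimes\dots\otimes R_{\Delta_l}\subseteq T .$$
By Claim B, all the $x_i$ lie in distinct old classes. Hence $x$ is $T$-generic over $\bar M$. Let $N=\bar M[x]$.

Let $c\subseteq\Phi$ consist of the edges given by Claim B for these diagrams. By (2), $c\in N$. Any two of the classes of the $x_i$ either lie in different components of $\Phi$ or are joined by a path in $c$. Since $\Phi$ is a forest, no path in $\Phi\setminus c$ joins them. So Claim A applies.

Let $D\in M[G]$ be dense in $R$, with name $\dot D\in M$. The set
$$D_0=\{r\in P_c:\ \exists\beta<\delta\ \ r\Vdash x{\restriction}\beta\in\dot D\}$$
is open in $P_c$ and belongs to $N$. By Claim A, there is $r\in G\cap P_c$ that either lies in $D_0$ or has no extension in $D_0$. We show that $r$ has such an extension. It follows that $r\in D_0$, and so $x$ meets $D$.

For $t\in T$ at a level where all the $\tau_\varepsilon$ are defined, put
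$$c(t)=\{(\sigma_\varepsilon(t_i),\tau_\varepsilon(t_j)):\ \varepsilon:i\to j\text{ is an arrow of some }\Delta_n\}.$$
In $V$, let $W$ be the set of such $t$ for which there are $r'\le r$ and $t'\le t$ with
$$a_{r'}\subseteq\operatorname{ht}(t),\qquad r'\Vdash t'\in\dot D,\qquad r'+c(t)\in P.$$
Then $W\in M$.

Every $x{\restriction}\beta$ with $\beta<\delta$ has an extension in $W$. To see this, work in $V[G]$. Choose $t'\ge x{\restriction}\beta$ in $D$, and choose $r'\le r$ in $G$ forcing $t'\in\dot D$. Extend $t'$ within $R$ to a node $t$ that solves all the diagrams and has height above $a_{r'}$. Then $c(t)\subseteq f$, so $r'+c(t)$ is a condition. Thus $t\in W$.

By elementarity and (F3), $x{\restriction}\gamma\in W$ for some $\gamma<\delta$. Choose a witness $r'\in M$. Since $r'+c=r'+c(x{\restriction}\gamma)$ is a condition, $r'\in P_c$. Therefore $r'\in D_0$, as required. ∎

## 6. The iteration

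Assume now that $V$ satisfies GCH and that $S$ is free in $V$.

Consider a countable support iteration $\langle P_\alpha,\dot Q_\alpha\rangle$ of length $\omega_2$, with names for increasing families $\mathcal T_\alpha$. Write $V_\alpha=V[G_\alpha]$. Call the iteration *admissible* if $\mathcal T_0$ is the family of cones of $S$, unions of the families are taken at limits, and in each $V_\alpha$ one of the following holds.

- $Q_\alpha$ is trivial, and $\mathcal T_{\alpha+1}=\mathcal T_\alpha$.
- $Q_\alpha=\operatorname{Sp}(U)$, where every finite product of members of $\mathcal T_\alpha$ forces that $U$ has no cofinal branch, and $\mathcal T_{\alpha+1}=\mathcal T_\alpha$.
- CH holds, $Q_\alpha=P(U)$ for an ordered Suslin tree $U$ onto which some member of $\mathcal T_\alpha$ has a morphism, and $\mathcal T_{\alpha+1}=\mathcal T_\alpha^+$.

The last two cases are allowed only if $\omega_1$ has been preserved and $S$ is Suslin. We shall see that this is always so. Shorter iterations are included by padding with trivial forcing.

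Proposition 7 gives generic conditions only for certain models, so we cannot quote the usual iteration theorems. We adapt their proofs; compare [MS, §4] and [A, §2].

Fix an admissible iteration and a model $M$ containing it. Choose pairwise disjoint dense sets $Y_\xi\subseteq S_\delta$ for $\xi\in M\cap\omega_2$. For $\alpha\in M\cap(\omega_2+1)$, let $(*)_\alpha$ be the following statement:

> $G_\alpha$ is $M$-generic, $M[G_\alpha]$ is good for $\mathcal T_\alpha$, and $\bigcup\{Y_\xi:\xi\in M\cap[\alpha,\omega_2)\}$ is separated.

By Lemma 2, $(*)_0$ holds.

**Proposition 8.** *Let $\alpha\le\gamma$ belong to $M\cap(\omega_2+1)$, and let $\dot p$ be a $P_\alpha$-name. Suppose that $q\in P_\alpha$ forces $(*)_\alpha$, $\dot p\in P_\gamma\cap M$ and $\dot p{\restriction}\alpha\in G_\alpha$. Then there is $q'\in P_\gamma$ with $q'{\restriction}\alpha=q$ that forces $(*)_\gamma$ and $\dot p\in G_\gamma$.*

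*Proof.* We use induction on $\gamma$ and may assume $\alpha<\gamma$.

Suppose $\gamma=\beta+1$. Apply the inductive hypothesis up to $\beta$. If $Q_\beta$ is nontrivial, then apply Lemma 3 or Proposition 7 in $V_\beta$ to $M[G_\beta]$ and the $\beta$-th coordinate of $\dot p$. In Proposition 7 use $Y=Y_\beta$. The members of the later $Y_\xi$ lie in distinct classes disjoint from $Y_\beta$, so they remain separated.

Suppose $\gamma$ is a limit. Choose $\alpha=\gamma_0<\gamma_1<\cdots$ cofinal in $M\cap\gamma$. List the dense open subsets of $P_\gamma$ in $M$ as $E_n$. List, with infinite repetition, all pairs $(x_n,\dot D_n)$ consisting of a finite tuple from $S_\delta$ and a $P_\gamma$-name in $M$.

Starting with $q_0=q$ and $\dot p_0=\dot p$, we construct $q_n\in P_{\gamma_n}$ and $P_{\gamma_n}$-names $\dot p_n$ such that $q_n$ forces
$$(*)_{\gamma_n},\qquad \dot p_n\in P_\gamma\cap M,\qquad \dot p_n{\restriction}\gamma_n\in G_{\gamma_n}.$$
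In $V_{\gamma_n}$, obtain $p_{n+1}$ by extending $p_n$ twice. Both extensions are made within $M$ and keep the restriction to $\gamma_n$ in $G_{\gamma_n}$.

1. If possible, extend to force $x_n{\restriction}\beta\in\dot D_n$ for some $\beta<\delta$.
2. Extend into $E_n$. This is possible because $G_{\gamma_n}$ is $M$-generic.

Apply the inductive hypothesis to $q_n$ and $\dot p_{n+1}{\restriction}\gamma_{n+1}$ to obtain $q_{n+1}$ with $q_{n+1}{\restriction}\gamma_n=q_n$.

Let $q'=\bigcup_nq_n$, and let $G_\gamma\ni q'$ be generic. Each $p_n$ has support in $M\cap\gamma$, and $p_n{\restriction}\gamma_m\in G_{\gamma_m}$ for every $m$. As in the usual proof of preservation of properness, it follows that $p_n\in G_\gamma$. In particular, $G_\gamma$ is $M$-generic. Hence
$$\mathcal T_\gamma\cap M[G_\gamma]=\bigcup_n\bigl(\mathcal T_{\gamma_n}\cap M[G_{\gamma_n}]\bigr).$$

The equivalence relations defining the classes at the stages $\gamma_n$ increase with $n$. Their union satisfies (G1) and (G2), and it keeps the required set separated.

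For (G3), let $x$ be a concatenation of points in distinct limit classes, and let $Q$ be the product of their trees. For all large $n$, these trees belong to $\mathcal T_{\gamma_n}\cap M[G_{\gamma_n}]$. By $(*)_{\gamma_n}$, the tuple $x$ is then $Q$-generic over $M[G_{\gamma_n}]$.

Let $D\in M[G_\gamma]$ be dense in $Q$. Choose names $\dot D,\dot Q\in M$, with $\dot Q$ a $P_{\gamma_m}$-name for some $m$. All sufficiently late $p_n$ force that $\dot D$ is dense in $\dot Q$. Take a sufficiently large $n$ with $(x_n,\dot D_n)=(x,\dot D)$. The set
$$\{t\in Q:\ \exists r\le p_n\ [\,r{\restriction}\gamma_n\in G_{\gamma_n}\text{ and }r\Vdash t\in\dot D\,]\}$$
is dense in $Q$ and belongs to $M[G_{\gamma_n}]$. So $x$ meets it, with a witness $r\in M[G_{\gamma_n}]\cap P_\gamma=M\cap P_\gamma$. Thus extension 1 was possible at step $n$, and $x$ meets $D$. ∎

Taking $\alpha=0$, we conclude that **every $P_\gamma$ is proper and forces that all members of $\mathcal T_\gamma$, including $S$, are Suslin.**

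**Lemma 9.** *$P_{\omega_2}$ is $\aleph_2$-cc, and $P_\alpha$ forces CH for every $\alpha<\omega_2$.*

*Proof.* We use the standard argument with isomorphic models; see [A]. Each iterand has size at most $\aleph_1$, so regard its underlying set as a subset of $\omega_1$. Equip $H(\theta)$ with a well-order.

Let $h:M\to M'$ be an isomorphism of countable elementary submodels that fixes the iteration. Then $M\cap\omega_1=M'\cap\omega_1$. It follows that $J=M\cap M'\cap\omega_2$ is an initial segment of both $M\cap\omega_2$ and $M'\cap\omega_2$. So $h$ fixes $J$ pointwise.

Let $G$ be a generic filter that is also $M$-generic. We show by induction on $\beta\in J$ that
$$p\in G_\beta\cap M\ \Longrightarrow\ h(p)\in G_\beta.\tag{3}$$
At a successor $\beta=\xi+1$, some $r\in G_\xi\cap M$ decides $p(\xi)$ to be an ordinal below $\delta$. Then $h(r)\in G_\xi$ decides $h(p)(\xi)$ to be the same ordinal, and $h(p){\restriction}\xi\in G_\xi$ by induction. At a limit $\beta$, the support of $h(p)$ lies in $J\cap\beta$, and $h(p){\restriction}\xi\in G_\xi$ for all $\xi\in J\cap\beta$. This proves (3).

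Given $\aleph_2$ conditions, CH provides two of them, $p$ and $p'$, and an isomorphism $h$ as above with $h(p)=p'$. By properness, take $G\ni p$ that is $M$-generic. Put $\rho=\sup J$. By (3), $p'{\restriction}\rho\in G_\rho$. The supports of $p$ and $p'$ are disjoint outside $\rho$, so $p$ and $p'$ are compatible.

Finally, suppose $p\in P_\alpha$ forces that $\dot r_\xi$, $\xi<\omega_2$, are distinct reals. Find $h$ as above that fixes $p$ and $\alpha$ and sends some $\dot r_\xi$ to $\dot r_\eta$, with $\xi\ne\eta$. Take $G\ni p$ that is $M$-generic. Every digit of $\dot r_\xi$ is decided by a member of $G_\alpha\cap M$. By (3), the two names have the same value, a contradiction. ∎

## 7. Proof of the theorem

By Lemma 9 and GCH, induction shows that each $P_\alpha$ in an admissible iteration has a dense subset of size at most $\aleph_2$. So at each stage there are at most $\aleph_2$ nice names for subsets of $\omega_1$. Every subset of $\omega_1$ in the final model appears at an intermediate stage.

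Standard bookkeeping therefore gives an admissible iteration whose final model $V_{\omega_2}$ has the following properties.

**(I)** For every tree $U$ there is $\alpha<\omega_2$ with $U\in V_\alpha$ such that either $Q_\alpha=\operatorname{Sp}(U)$, or some finite product of members of $\mathcal T_\alpha$ forces over $V_\alpha$ that $U$ has a cofinal branch.

**(II)** If $U$ is an ordered Suslin tree and some member of $\mathcal T_{\omega_2}$ has a morphism onto $U$, then $Q_\alpha=P(U)$ for unboundedly many $\alpha$.

For (I), we use closure under cones to pass below a condition forcing a branch. For (II), note that a tree that is Suslin in $V_{\omega_2}$ is Suslin in each intermediate model containing it.

Work in $V_{\omega_2}$, where $S$ is Suslin.

**Lemma 10.** *For every Suslin tree $U$ there is a morphism $S\to U$.*

*Proof.* The tree $U$ was not specialized. By (I), there are $\alpha$ and $T_1,\dots,T_k\in\mathcal T_\alpha$ whose product forces over $V_\alpha$ that $U$ has a cofinal branch.

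Order each $T_i$. By (II), choose $\alpha\le\alpha_1<\dots<\alpha_k$ with $Q_{\alpha_i}=P(T_i)$. Let $f_i$ be the isomorphism added at stage $\alpha_i$.

Let $b$ be $S$-generic over $V_{\omega_2}$, and let $b_i$ be the branch generated by $f_i[b]$. By Lemma 4(c), $b_i$ is $T_i$-generic over $V_{\alpha_i}[b]$. This model contains $b_j$ for all $j<i$. So $(b_1,\dots,b_k)$ is generic over $V_\alpha$ for the product, and $U$ has a cofinal branch in $V_{\omega_2}[b]$. Now apply Lemma 1. ∎

### Proof of (1)

Let $U$ be an ordered Suslin tree. Apply Lemma 10 and (F1) to each cone of $U$. We find that, for densely many $u\in U$, some morphism $S\to U$ has a range containing $U^u$ on a club of levels. Choose a maximal antichain $\{u_n:n<\omega\}$ of such nodes, allowing repetitions, and corresponding morphisms $\pi_n$.

Choose an infinite maximal antichain $\{s_n:n<\omega\}$ in $S$. By (II) and Lemma 4(b), there are club isomorphisms $g_n:S^{s_n}\to S$.

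Take a club on which all the $g_n$ and $\pi_n$ are defined, and whose minimum exceeds the heights of all the $s_n$ and $u_n$. On this club,
$$\pi=\bigcup_n\pi_n\circ g_n$$
is a morphism from $S$ onto $U$. By (II) and Lemma 4(b), the ordered trees $S$ and $U$ are isomorphic on a club. This proves (1).

### Proof of (2)

A Suslin line exists because a Suslin tree does [DJ]. Let $L$ be any Suslin line. We build the usual partition tree $T_L$, whose nodes are nonempty open intervals ordered by reverse inclusion.

- The root is $L$.
- Given a node $I$, use the ccc to choose an increasing sequence $\langle z_n:n\in\mathbb Z\rangle$ that is coinitial and cofinal in $I$. The immediate successors of $I$ are the intervals $(z_n,z_{n+1})$.
- At a limit level, take the nonempty interiors of intersections along branches through all earlier levels.

Incomparable nodes are disjoint, so all antichains are countable. Every node splits, so all chains are countable as well.

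For $\alpha<\omega_1$, the endpoints of nodes of height at most $\alpha$ form a countable set, which is nowhere dense in $L$. By induction on $\beta\le\alpha$, any nonempty open interval avoiding this set is contained in a node of height $\beta$. So every level has dense union, and every node has extensions at all higher levels. With each level ordered from left to right, $T_L$ is an ordered Suslin tree.

Let $\ell(I)$ be the left endpoint of a nonroot node $I$. For distinct nonroot nodes $I$ and $J$, the endpoints $\ell(I)$ and $\ell(J)$ are distinct, and
$$\ell(I)<\ell(J)\iff I\supsetneq J\ \text{ or }\ I\text{ lies entirely to the left of }J.\tag{4}$$

For every unbounded $C\subseteq\omega_1\setminus\{0\}$, the set $\ell[T_L{\restriction}C]$ is dense in $L$. Indeed, let $z<z'<z''$. The nodes containing a fixed point of $L$ form a countable chain. So for large $\alpha\in C$, no node of height $\alpha$ contains $z'$ or $z''$. Some node of that height meets $(z',z'')$ and is therefore contained in it. Its left endpoint lies in $(z,z'')$.

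Now let $L$ and $L'$ be Suslin lines. By (1), the ordered trees $T_L$ and $T_{L'}$ are isomorphic on a club. By (4), this gives an order isomorphism between dense subsets of $L$ and $L'$. By Dedekind completeness it extends to an isomorphism $L\cong L'$.

### Proof of (3)

For each $s\in S$, choose distinct immediate successors $s^0,s^1$. The pairs $(s^0,s^1)$ form an uncountable antichain in $S\otimes S$. Extending them gives an uncountable antichain in the restriction of $S\otimes S$ to any club.

By the proof of (1), every product of two Suslin trees is club isomorphic to $S\otimes S$, so it is not Suslin. Since cones of Suslin trees are Suslin, there is no $2$-free Suslin tree. ∎

The iteration adds reals cofinally often. I do not know whether the conclusions of the theorem are consistent with CH.
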